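\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\bC}{\mathbb{C}}\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Bx}{\mathbf{x}}\newcommand{\Bv}{\mathbf{v}}
\newcommand{\Bz}{\mathbf{z}}\newcommand{\BG}{\mathbf{G}}
\newcommand{\sA}{\mathsf{A}}\newcommand{\sB}{\mathsf{B}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Power-free values of polynomials]{Power-free values of polynomials and the determinant method along a flag}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a square-free polynomial of degree $d$ in any number of variables takes $k$-free values with the expected density when $k>19d/27$. In one variable it suffices that $k\ge (d+2)/3$, or that $k\ge d/4+c(\log d)^2$, and we also obtain the density of square-free values of quintics. For binary forms it suffices that $k\ge d/8+c(\log d)^2$. All of these results hold for prime inputs too.
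\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F\in\bZ[x_1,\dots,x_n]$ be non-constant and square-free over $\bQ$, and let $d$ be the largest degree of an irreducible factor of $F$. For $k\ge2$ put
\[N_{F,k}(B)=\#\{\Bx\in\bZ^n\cap[-B,B]^n: F(\Bx)\text{ is $k$-free}\}.\]
It is conjectured that $N_{F,k}(B)/(2B)^n$ always tends to the product of the local densities. The problem is to prove this with $k$ as small as possible in terms of $d$.

For $n=1$, Erd\H{o}s \cite{Erd} found infinitely many $(d-1)$-free values, and Hooley \cite{Hoo1} determined their density. Nair \cite{Nair} reached $k\ge(\sqrt2-\frac12)d$, Heath-Brown \cite{HB2} reached $k\ge(3d+2)/4$, and Browning \cite{Br}, using work of Salberger \cite{Sal}, reached $k\ge(3d+1)/4$. For the binomials $x^d+c$, Heath-Brown \cite{HB4} needs only $k\ge(5d+3)/9$. A recent preprint of OpenAI \cite{OAI} settles $k=d-2$ for $4\le d\le8$, and with it the square-free values of quartics.

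For arbitrary $n$, Lapkova and Xiao proved the conjecture when $k\ge(3d+1)/4$ in \cite{LX}, and treated $k=d-1$ in low degree in \cite{LX2}. For binary forms one has the ranges $k\ge(d-1)/2$ of Greaves \cite{Gre} and $k>7d/18$ of Xiao \cite{X}. For other polynomials in two variables there are also lower bounds, due to Hooley \cite{Hoo2} and Browning \cite{Br}. Results conditional on the $abc$-conjecture were given by Granville \cite{Gra} and Poonen \cite{Po}.

Our main theorem lowers the constant $3/4$ to $19/27$ for every $n$, and to $1/4$ for $n=1$. It also lowers $7/18$ to $1/8$.

\begin{theorem}\label{MT1}
There is an absolute constant $c$ such that
\[N_{F,k}(B)=(C_{F,k}+o(1))(2B)^n\]
in each of the following cases:
\begin{itemize}
\item[(a)] $n$ is arbitrary and $k>19d/27$;
\item[(b)] $n=1$, and either $k\ge(d+2)/3$ or $(d,k)=(5,2)$;
\item[(c)] $n=1$ and $k\ge d/4+c(\log d)^2$;
\item[(d)] $F$ is a binary form and $k\ge d/8+c(\log d)^2$.
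\end{itemize}
\end{theorem}

Here
\[C_{F,k}=\prod_p\left(1-\frac{\rho_F(p^k)}{p^{kn}}\right),\]
where $\rho_F(q)$ counts the zeros of $F$ in $(\bZ/q\bZ)^n$. The product is positive unless some $p^k$ divides every value of $F$. Case (b) gives square-free values up to degree $5$, cube-free values up to degree $7$, and $4$-free values up to degree $10$. For example, $x^5+2$ is square-free for a positive proportion of integers $x$.

The same ranges hold for prime inputs. Let $\rho_F^*(q)$ count the zeros of $F$ in $((\bZ/q\bZ)^\times)^n$.

\begin{theorem}\label{MT2}
In each of the cases (a)--(d), the number of $n$-tuples of primes $p_i\le B$ for which $F(p_1,\dots,p_n)$ is $k$-free is
\[(C'_{F,k}+o(1))\frac{B^n}{(\log B)^n},\qquad C'_{F,k}=\prod_p\left(1-\frac{\rho^*_F(p^k)}{\varphi(p^k)^n}\right).\]
\end{theorem}

We do not prove the full conjecture. In one variable, the first case we leave open is that of square-free values of sextics.

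The proofs use the real and $p$-adic determinant methods of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB1}. In cases (b)--(d) we write $x-\theta=\alpha^k\beta$ in a number field and confine the direction of $\alpha$ to a small box, as Heath-Brown \cite{HB3} and Reuss \cite{Reu} did. The closest earlier work is \cite{OAI}. It follows this real step by a $p$-adic one, separates equations in $\alpha$ or $\beta$ alone from mixed equations, and studies exceptional curves and planes through ramification. We use all three ideas.

The new ingredient is Theorem \ref{flag}. Successive congruences confine a typical solution to a flag of subvarieties, and we construct one non-zero determinant that detects the congruences on every member of the flag. A real estimate on the largest variety then constrains the number of points on all the smaller ones. Without a real estimate one recovers, in essence, the counting theorem of \cite[\S3]{OAI}, and that special case is all we need for (a), (c) and (d).

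\section{Preliminaries: reduction to large primes}

We use Ekedahl's sieve \cite{Eke} in the following form; see \cite[Theorem 3.3]{Bha}.

\begin{lemma}\label{Eke}
Let $G,G'\in\bZ[\Bx]$ be coprime over $\bQ$. The number of $\Bx\in\bZ^n\cap[-B,B]^n$ such that some prime $p>Y$ divides both $G(\Bx)$ and $G'(\Bx)$ is $O(B^n/Y+B^{n-1})$.
\end{lemma}

Sections \ref{S3}--\ref{S5} prove the following estimate.

\begin{proposition}\label{tail}
Let $F$ be irreducible and satisfy one of (a)--(d). Then, for some $\varpi>0$,
\[N_3(B):=\#\{\Bx\in\bZ^n\cap[-B,B]^n:p^k\mid F(\Bx)\text{ for some }p>B^{1-\varpi}\}\ll B^{n-\varpi}.\]
\end{proposition}

\subsection{Integer inputs}
We deduce Theorem \ref{MT1} as in \cite{LX}. The zeros of $F$ modulo $p$ number $O(p^{n-1})$, and $O(p^{n-2})$ of them are singular. Hence $\rho_F(p^2)\ll p^{2n-2}$, and both Euler products converge absolutely. For fixed $Y$, the $\Bx$ with $p^k\nmid F(\Bx)$ for all $p\le Y$ have as density the partial product of $C_{F,k}$ over $p\le Y$.

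Let $Y$ be large, and suppose that $p^k\mid F(\Bx)$ with $p>Y$. Then either $p$ divides the values of two irreducible factors of $F$, or $p^k\mid G(\Bx)$ for one such factor $G$. Say $G$ involves $x_1$. Lemma \ref{Eke} handles the first possibility, and also the second when $p\mid\partial_1G(\Bx)$. Otherwise $p,x_2,\dots,x_n$ leave $O(B/p^2+1)$ values of $x_1$. We use this for $p\le B^{1-\varpi}$, and Proposition \ref{tail} for larger $p$. The primes $p>Y$ therefore remove
\begin{equation}\label{sieve}O(B^n/Y+B^{n-\varpi})\end{equation}
points. Now let $B\to\infty$ and then $Y\to\infty$.

\subsection{Prime inputs}
For Theorem \ref{MT2}, the primes $p\le Y$ are handled by the prime number theorem in progressions. By the Siegel--Walfisz theorem, each $p$ with $Y<p\le(\log B)^{n+1}$ removes $O(\pi(B)^n/p^2)$ prime tuples. By \eqref{sieve}, all larger primes remove $O(B^n/(\log B)^{n+1})$ tuples. We conclude as before.

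\section{The determinant method along a flag}\label{S3}

\subsection{Typical solutions}
To avoid nested pigeonhole arguments we use Hrushovski's coarse pseudo-finite dimension \cite{Hru}, and recall what we need. Take a non-principal ultrapower, indexed by $\bN$, of $(V_{\omega+\omega},\in,\prec)$, where $\prec$ is a well-ordering. It is $\aleph_1$-saturated and contains ${}^*\bZ$, ${}^*\bQ$ and ${}^*\bC$. Fix an unlimited positive $B\in{}^*\bZ$. Implied constants, dimensions and degrees are standard, and $o(1)$ denotes an infinitesimal.

A \emph{parameter} $C$ is a finite tuple from the ultrapower that includes $B$. The elements of ${}^*\bC$ definable from $C$ form a countable field $K_C$, which is algebraically closed because of $\prec$. A \emph{copy} of a tuple $P$ over $C$ is a tuple satisfying the same formulas over $C$. Put
\[\delta(P/C)=\inf\{\operatorname{st}(\log_B\#S): S\ni P\text{ is hyperfinite and definable from }C\},\]
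where $\operatorname{st}$ is the standard part. Taking unions of fibres gives
\begin{equation}\label{sub}\delta(P/C)\le\delta(Q/C)+\delta(P/C,Q).\end{equation}
By saturation, an internal set of size $B^{a+o(1)}$ contains a point $P$ with $\delta(P/B)\ge a$.

Fix $P\in{}^*\bZ^N$ of size $B^{O(1)}$. Its \emph{locus} $Z_C$ is the smallest variety over $K_C$ containing $P$. It is geometrically irreducible, and $P$ is a smooth point of it. The trivial bound for integer points on a variety gives
\begin{equation}\label{triv}\delta(P/C)\le a\dim Z_C\qquad\text{if }|P|\ll B^a.\end{equation}

\begin{lemma}\label{copy}
Let $C\subset C'$, and let $L\supset K_C$ be a countable subfield of ${}^*\bC$. There is a copy $C''$ of $C'$ over $C$ such that $K_{C''}$ and $L$ are linearly disjoint over $K_C$.
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_t$ be $C$-definable functions such that the $f_a(C')$ are linearly independent over $K_C$, and let $S\ni C'$ be $C$-definable. The vectors $(f_a(C''))_a$ with $C''\in S$ span ${}^*\bC^t$, since otherwise the $\prec$-least non-zero linear form killing them would be defined over $K_C$. So a given non-zero element of $K_{C'}\otimes_{K_C}L$ has non-zero value at some $C''\in S$. This ring is a domain, so the same holds for finitely many elements at once. Now apply saturation.
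\end{proof}

In particular the copies of $P$ over $C$ are Zariski dense in $Z_C$. By Cramer's rule, the ideal of $Z_C$ thus has generators with integer coefficients of size $B^{O(1)}$, and we may take these to be definable from $C$.

\subsection{The main inequality}
A \emph{system} is a finite list $g=(g_i)$ of polynomials with standard algebraic integer coefficients and standard weights $w_i>0$, such that $|g_i^\sigma(P)|\le B^{w_i+o(1)}$ for all $\sigma\in\operatorname{Gal}(\overline\bQ/\bQ)$. Let $H_Z(D)$ be the dimension of the space of functions on $Z$ spanned by the monomials in $g$ of weight at most $D$. If $g$ is generically finite on $Z$ and $\dim Z=m\ge1$, put
\[\vol(Z)=\lim_{D\to\infty}\frac{m!\,H_Z(D)}{D^m},\qquad v(Z)=\vol(Z)^{1/m}.\]
If $g$ is generically finite on $Z_C$, then it is so on $Z_{C'}$ for all $C'\supset C$. We use two standard facts. If $g(Z)$ is a hypersurface of weighted degree $\Delta$, then $\vol(Z)=\Delta/\prod w_i$. If $g'$ is a sublist of $g$ and $g(Z)\to g'(Z)$ has degree $t$, then the volume for $g$ is at least $t$ times the volume for $g'$.

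Let $V=Z_C$ have dimension $e\ge1$, with $g$ generically finite on $V$. We call a real number $M$ \emph{admissible for $C$} if the following holds as the standard integer $D$ tends to infinity. With $H=H_V(D)$, the above space has a basis of monomials $G_1,\dots,G_H$ such that
\[\log_B|\det(G_a^\sigma(P_b))|\le\Big(\frac{M}{e+1}+o_D(1)\Big)DH\]
for all $\sigma$ and all copies $P_1,\dots,P_H$ of $P$ over $C$. A basis chosen greedily by weight has mean weight $(e/(e+1)+o_D(1))D$. So $M=e$ is always admissible.

\begin{theorem}\label{flag}
Let $C_1$ be a parameter and let $\ep>0$ be standard. There are parameters $C_1\subset\dots\subset C_{l+1}$, with $l\ge0$, and real numbers $h_1,\dots,h_l\ge0$ with the following properties. Write $Z_i=Z_{C_i}$ and $m_i=\dim Z_i$.
\begin{itemize}
\item[(i)] $m_1>\dots>m_l\ge1$, $\delta(P/C_i)>0$ for $i\le l$, and $\delta(P/C_{l+1})=0$.
\item[(ii)] $\delta(P/C_1)\le h_1+\dots+h_{i-1}+\delta(P/C_i)+\ep$ for $i\le l+1$.
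\item[(iii)] For every system $g$, if $C\subset C_i$ and $M$ is admissible for $C$, then
\[\sum_{i\le j\le l}h_jv(Z_j)\le M.\]
\end{itemize}
In particular, every admissible number is non-negative.
\end{theorem}

\begin{corollary}\label{LP}
Suppose that $\phi_1\ge\phi_2\ge\dots\ge0$ and $1/v(Z_j)\le\phi_{m_j}$ for all $j$. Put $\Phi(M)=\int_0^M\phi_{\lceil t\rceil}\,dt$. Then $\sum h_j\le\Phi(m_1)$, and $\sum h_j\le\Phi(M)$ for every $M$ admissible for some $C\subset C_1$. The same holds with $j$ restricted to any subset.
\end{corollary}

\begin{proof}
Lay intervals of lengths $h_lv(Z_l),\dots,h_1v(Z_1)$ end to end, starting at $0$. By (iii), the one with index $j$ lies in $[0,\min(m_j,M)]$, where the integrand is at least $1/v(Z_j)$.
\end{proof}

\subsection{Proof of Theorem \ref{flag}}
We first construct the determinant, using generalized Wronskians and an Okounkov body (compare \cite{LM}).

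\begin{lemma}\label{tree}
Let $E_0\subset\dots\subset E_{l+1}$ be parameters, the last containing $P$. Let their loci have dimensions $e=m_0\ge\dots\ge m_{l+1}=0$, where $e\ge1$, and let $g$ be generically finite on $V=Z_{E_0}$. For each $D$ there are a set $\Gamma_D\subset\bN^e$ of size $H=H_V(D)$ and copies $(E_1^\nu,\dots,E_{l+1}^\nu,P^\nu)$ over $E_0$, indexed by $\nu\in\Gamma_D$, such that:
\begin{itemize}
\item[(i)] $E_i^\nu$ depends only on $(\nu_j)_{j>m_i}$;
\item[(ii)] $\det(G_a(P^\nu))\ne0$ for any monomial basis $G_1,\dots,G_H$ as above;
\item[(iii)] if $m=m_i\ge1$, the sizes $H_b$ of the fibres of $\nu\mapsto(\nu_j)_{j>m}$ on $\Gamma_D$ satisfy
\[\sum_bH_b(m!H_b)^{1/m}\ge\Big(\frac{m+1}{e+1}v(Z_{E_i})+o_D(1)\Big)DH.\]
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Coordinates.} Put $K_i=K_{E_i}$, $K=K_{l+1}$ and $\Bz=g(P)$. Choose a well-ordered transcendence basis of $K/K_0$ such that each $K_i/K_0$ has an initial segment as a transcendence basis. As its elements are adjoined in turn, the transcendence degree of $\Bz$ drops by one at exactly $e$ of them, say $t_e<\dots<t_1$. Let $L_j$ be the algebraic closure of the field generated over $K_0$ by the elements before $t_j$. Let $Y_j$ be the locus of $\Bz$ over $L_j$, and put $Y_0=\{\Bz\}$. Then $\dim Y_j=j$, the point $\Bz$ is smooth on $Y_j$, and $Y_{m_i}$ is the closure of $g(Z_{E_i})$.

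The derivations $\partial_j=\partial/\partial t_j$ of $K$ commute, and $\partial_1,\dots,\partial_j$ kill $L_j$. So $\partial_j\Bz$ is tangent to $Y_j$. It is not tangent to $Y_{j-1}$. Indeed, such tangent vectors come from derivations over $L_j(t_j)$, whereas $\partial_jt_j=1$ and $t_j$ is algebraic over $L_j(\Bz)$. Therefore $\exp(\sum y_j\partial_j)\Bz$ defines formal coordinates $y_1,\dots,y_e$ on $Y_e$ at $\Bz$, in which $Y_j$ is given by $y_{j+1}=\dots=y_e=0$.

\emph{The set $\Gamma_D$.} Order $\bN^e$ lexicographically, with $\nu_e$ most significant. Expand each non-zero $K$-linear combination of the $G_a$ in $y$, and let $\Gamma_D$ be the set of least exponents that occur. Then
\[\#\Gamma_D=H,\qquad\#(\Gamma_D\cap\bN^{m_i})=H_{Z_{E_i}}(D),\qquad\Gamma_D+\Gamma_{D'}\subset\Gamma_{D+D'}.\]
Put $\BG=(G_a(P))_a\in K^H$. Then $\nu\notin\Gamma_D$ exactly when $\partial^\nu\BG$ lies in the $K$-span of the $\partial^\mu\BG$ with $\mu<\nu$. Consequently
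\begin{equation}\label{wr}\det(\partial^\nu\BG)_{\nu\in\Gamma_D}\ne0.\end{equation}
Differentiating such a linear relation shows that the complement of $\Gamma_D$ is stable under increasing a coordinate. Thus $\Gamma_D$ is a down-set.

\emph{Proof of (iii).} For large $D$ the set $\Gamma_D$ contains the $j$-th unit vector: take a polynomial that vanishes on $Y_{j-1}$ and has non-zero derivative along $\partial_j\Bz$. So $\Gamma_D$ contains a simplex of side $\gg D$. If some $\nu\in\Gamma_D$ has a coordinate $T$, it follows that $\#\Gamma_{2D}\gg TD^{e-1}$, whence $T\ll D$. The closure $\Omega$ of $\bigcup_D\Gamma_D/D$ is therefore a compact convex down-set.

Given $\ep'>0$, there is a $D_0$ such that each point of $(1-\ep')\Omega$ lies coordinatewise below a point of $\Gamma_{D_0}/D_0$. Taking multiples gives $(1-2\ep')D\Omega\cap\bN^e\subset\Gamma_D\subset D\Omega$ for large $D$. We may thus replace counts by volumes.

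The case $m=e$ is trivial. Otherwise let $\rho(y)^m$ be the volume of the slice of $\Omega$ above $y\in\bR^{e-m}$. The function $\rho$ is largest at $0$, where $m!\rho(0)^m=\vol(Z_{E_i})$. By the Brunn--Minkowski inequality it is concave on its support. So if $f(t)$ is the measure of $\{\rho\ge t\rho(0)\}$, then $f(t)/(1-t)^{e-m}$ is non-decreasing on $(0,1)$. Chebyshev's integral inequality gives
\[\frac{\int\rho^{m+1}}{\rho(0)\int\rho^m}=\frac{(m+1)\int_0^1t^mf(t)\,dt}{m\int_0^1t^{m-1}f(t)\,dt}\ge\frac{(m+1)\int_0^1t^m(1-t)^{e-m}\,dt}{m\int_0^1t^{m-1}(1-t)^{e-m}\,dt}=\frac{m+1}{e+1},\]
which is (iii).

\emph{Proof of (i) and (ii).} Choose the copies one at a time, level by level, in the pattern required by (i). By Lemma \ref{copy} we can make each new field $K_{E_{i+1}^\nu}$ linearly disjoint over $K_{E_i^\nu}$ from the compositum of all earlier ones. The ring $R$ generated by these fields is then their iterated tensor product.

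Consider the homomorphisms $\exp(T\sum\nu_j\partial_j):K\to K[[T]]$. On $K_i$ they depend only on $(\nu_j)_{j>m_i}$, because $\partial_1,\dots,\partial_{m_i}$ kill $K_i$. Together they therefore define a homomorphism $R\to K[[T]]$, which sends the row $(G_a(P^\nu))_a$ to $\exp(T\sum\nu_j\partial_j)\BG$. As $\Gamma_D$ is a down-set, row operations replace this by
\[\prod_j(\exp(T\partial_j)-1)^{\nu_j}\BG=T^{|\nu|}(\partial^\nu\BG+O(T)).\]
By \eqref{wr}, the image of the determinant is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flag}]
Suppose that $C_i$ has been found. If $\delta(P/C_i)=0$ we stop. Otherwise $m=m_i\ge1$. Choose $N-m$ of the integer equations of $Z_i$ and a Jacobian minor that is non-zero at $P$. Its value has size $B^{O(1)}$, so it is not divisible by some prime $\ell_i\ll\log B$ different from $\ell_1,\dots,\ell_{i-1}$. By Hensel's lemma, the solutions of these equations that are congruent to $P$ modulo $\ell_i$ are given by $\ell_i$-adically integral power series in $m$ of the coordinates.

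For rational $\tau>0$ let $q(\tau)$ be the least power of $\ell_i$ exceeding $B^\tau$. Put $C(\tau)=(C_i,\ell_i,P\bmod q(\tau))$ and $C(0)=C_i$. Then $\delta(C(\tau)/C_i)\le m\tau$, and $Z_{C(\tau)}$ is a point for large $\tau$. Fix a positive rational $\ep'<\ep/N^2$, and let $\tau_i+\ep'$ be the least positive multiple of $\ep'$ at which the locus differs from $Z_i$. Put
\[h_i=m\tau_i,\qquad E_i=C(\tau_i),\qquad C_{i+1}=(E_i,C(\tau_i+\ep')).\]
This gives (i), and (ii) follows from \eqref{sub}. Note that $Z_{E_i}=Z_i$.

For (iii), apply Lemma \ref{tree} to $C\subset E_i\subset\dots\subset E_l\subset(C_{l+1},P)$. We obtain a non-zero algebraic integer $\Delta=\det(G_a(P^\nu))$. Take a fibre of size $H_b$ at a level $j$ with $\tau_j>0$, and write $m=m_j$. Its points are congruent modulo a prime power $q>B^{\tau_j}$, and lie in one smooth residue class of one copy of $Z_j$. Expand in the $m$ local coordinates, as in \cite[\S3]{HB1}. Every $H_b\times H_b$ minor of the corresponding rows is then divisible by $q$ raised to the least total degree of $H_b$ distinct monomials in $m$ variables. This exponent is
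\[\frac m{m+1}H_b(m!H_b)^{1/m}+O(H_b).\]
Fibres at different levels that meet use different primes, so the fibres using a given prime are disjoint. By Laplace expansion, the product of all these prime powers divides $\Delta$. By Lemma \ref{tree}(iii), its logarithm to base $B$ is at least
\[\Big(\frac1{e+1}\sum_{j\ge i}h_jv(Z_j)+o_D(1)\Big)DH,\qquad e=\dim Z_C.\]
Some Galois conjugate of $\Delta$ is at least as large as this product. Letting $D\to\infty$ proves (iii).
\end{proof}

\section{Estimate of $N_3(B)$: any number of variables}\label{S4}

\subsection{A typical counterexample}\label{start}
Suppose that Proposition \ref{tail} fails, in any of the four cases. Taking counterexamples with $\varpi\to0$ and passing to the ultrapower, we obtain $\Bx\in{}^*\bZ^n\cap[-B,B]^n$ and a prime $p$ with
\[\delta(\Bx/B)=n,\qquad F(\Bx)=yp^k\ne0,\qquad p=B^{\eta+o(1)},\qquad1\le\eta\le d/k.\]
By \eqref{triv}, no standard non-zero polynomial vanishes at $\Bx$. The prime $p$ is definable from $(B,\Bx)$, being one of $O(1)$ large prime factors of $F(\Bx)$. By Lemma \ref{Eke} with $Y=B^{1/2}$,
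\begin{equation}\label{cop}p\nmid G(\Bx)\quad\text{for every standard $G\in\bZ[x_1,\dots,x_n]$ coprime to $F$.}\end{equation}

Suppose that $k\eta=d$, and say $F$ involves $x_1$. Then $|y|=B^{o(1)}$, so $\delta(x_1/C)=1$ for $C=(B,y,x_2,\dots,x_n)$. The locus of $(x_1,p)$ over $C$ is the irreducible curve $yz^k=F(x,x_2,\dots,x_n)$, which has volume at least $k$ for the weights $1,\eta$. Theorem \ref{flag} gives $1\le1/k$, which is absurd. Hence
\begin{equation}\label{eta}k\le k\eta<d.\end{equation}

\subsection{Case (a)}
For $n=1$, condition (a) implies (b), which is treated in Section \ref{S5}. We may make a unimodular change of variables at the outset, and discard the variables that do not occur. So we assume that $n\ge2$, that the directional derivative $\partial_\Bv F$ is non-zero for all non-zero $\Bv\in\bZ^n$, and that $x_1^d$ occurs in $F$. By (a) and \eqref{eta} we have $k\ge3$. Put $w=d-k\eta>0$. As $2k>d$ and $\eta\ge1$,
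\begin{equation}\label{827}w\le\eta w\le d-k<8d/27.\end{equation}

Let $C_1=(B,x_3,\dots,x_n)$, and let $F_0$ be the polynomial in two variables obtained by fixing $x_3,\dots,x_n$. It has degree $d$ and a standard leading form. It is square-free, since the discriminant of $F$ in $x_1$ does not vanish at $\Bx$. The point $P=(x_1,x_2,y,p)$ lies on the threefold $F_0=yz^k$, and $\delta(P/C_1)=2$. In particular $x_1,x_2$ are algebraically independent over $K_{C_1}$. Our system consists of the coordinates $x_1,x_2,y,z$, with weights $1,1,w,\eta$.

\begin{lemma}
There is a $v_0>3/2$ such that $v(Z_C)\ge v_0$ whenever $C\supset C_1$ and $\delta(P/C)>0$.
\end{lemma}

Theorem \ref{flag} then gives $2\le3/v_0+\ep$ for every $\ep>0$. This contradiction proves case (a).

\begin{proof}
Let $Z=Z_C$ and $L=K_C(x_1,x_2)$. Suppose first that $z$ is transcendental over $L$. The functions $z^iy^j=F_0^jz^{i-kj}$ with $i<k$ or $j=0$ are then linearly independent over $L$. Counting them gives
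\[\vol(Z)\ge1/\eta+k/w=d/(\eta w)>27/8,\]
which suffices since $\dim Z\le3$. From now on let $z$ have finite degree $t$ over $L$.

Suppose that $Z$ is a surface. Then $\vol(Z)\ge t$, so we may assume that $t\le2$. Taking norms to $L$ gives $F_0^t=\mathrm N(y)\mathrm N(z)^k$. Let $j$ be the total degree of the components of $F_0=0$ along which $\mathrm N(z)$ vanishes. The function $\mathrm N(y)$ has a pole of order at least $k-t$ along these, and a zero of order at least $t$ along the other components. So its numerator or denominator has degree at least
\[\max\{(k-t)j,\,t(d-j)\}\ge dt(k-t)/k\ge2d/3.\]
If $y$ has degree $t/t'$ over $L$, then $\pm\mathrm N(y)$ is the $t'$-th power of a quotient of two coefficients of the irreducible equation of $y$ over $K_C[x_1,x_2]$. That equation thus has weighted degree at least $2d/(3t')$. Hence $\vol(Z)\ge2d/(3w)>9/4$.

Finally suppose that $Z$ is a curve with $\vol(Z)<2$. Then $Z$ maps birationally to a line $(x_1,x_2)+s\Bv$, with $\Bv\in{}^*\bZ^2$ primitive. On it $y$ and $z$ are rational functions of $s$ with integer coefficients of size $B^{O(1)}$. If one of them is not a polynomial, its denominator divides a non-zero resultant at each integer point. This leaves $B^{o(1)}$ points, contrary to $\delta(P/C)>0$. So both are polynomials, and $\deg z\le1$ because $2k>d$.

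Suppose that $z$ is constant. Then $\deg y<d$, for otherwise $\vol(Z)\ge d/w>2$. So $\Bv$ is a zero of the leading form of $F_0$, and is therefore standard. By \eqref{cop}, $p\nmid\partial_\Bv F(\Bx)$. On our line $F_0$ has at most $d$ roots modulo $p^k$ that are simple modulo $p$. Hence $\delta(P/C)=0$, a contradiction.

Suppose that $z=c_0(as+a')$, with $a\ne0$ and $a,a'$ coprime integers. The copies of $P$ give infinitely many prime values of $z$, so the numerator of $c_0$ is $\pm1$. Taking $s=0$ shows that $p\mid a'$. The point of the line with $s=-a'/a$ is thus congruent to $(x_1,x_2)$ modulo $p$, and by \eqref{cop} it is a smooth point of $F_0=0$. The line is not a component of this curve, and meets it there with multiplicity at least $k\ge3$. A reduced plane curve has only finitely many such inflectional tangents. So the line is defined over $K_{C_1}$, contrary to the independence of $x_1,x_2$.
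\end{proof}

\section{Estimate of $N_3(B)$: one variable and binary forms}\label{S5}

\subsection{Factorization}
We keep the notation of \S\ref{start}, so $d\ge3$. If $n=1$ we homogenize $F$ and put $x_1=x$, $x_2=1$. Let $\theta$ be a root of $F(X,1)$. For elements of $\bQ(\theta)$, subscripts $1,\dots,d$ denote the conjugates.

The prime $p$ is unlimited, and $p\nmid x_2$ by \eqref{cop}. Hence exactly one prime $\mathfrak p$ above $p$ divides $x_1-\theta x_2$. It has norm $p$ and occurs with exponent at least $k$. By Minkowski's theorem there is a non-zero $\alpha\in\mathfrak p$ with all $|\alpha_i|\ll p^{1/d}$, and we choose one definably from $(B,\Bx)$. Then $|\alpha_i|\asymp p^{1/d}$, the ideal $(\alpha)\mathfrak p^{-1}$ is standard, and
\begin{equation}\label{fac}\alpha_i^k\beta_i=x_1-\theta_ix_2\qquad(1\le i\le d),\end{equation}
where $\beta$ has a standard denominator.

Let $P$ be the integer coordinate vector of a standard multiple of $\alpha^{\otimes k}\otimes\beta$. Then $\delta(P/B)=n$. For $I\subset\{1,\dots,d\}$ with $\#I\ge2$, the products $\alpha_{j_1}\cdots\alpha_{j_k}\beta_i$ with indices in $I$ are linear forms in $P$ of size $O(B)$, and their span contains $x_1$ and $x_2$. After clearing a standard denominator they form a system $g_I$ with all weights $1$. We write $\vol_I$ for its volume, which is the degree of the image and increases with $I$. We omit $I$ when it is the full set. Square brackets denote projective points.

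\begin{lemma}\label{zero}
If $\alpha_i/\alpha_j\in K_C$ for some $i\ne j$, then $\delta(P/C)=0$. For $n=1$, the same holds if $[\beta]$ is defined over $K_C$.
\end{lemma}

\begin{proof}
The conjugates of $\mathfrak p$ are pairwise coprime, so $p$ is the largest rational prime involved in the factorization of $\alpha_i/\alpha_j$. Thus $p$ is definable from $C$, and $x_1/x_2$ lies in one of at most $d$ classes modulo $p^k$. For $n=1$ this leaves $O(1)$ values of $x$. In case (d) we may take $c\ge3$, so that $k\ge3$ and $p^k>2B^2$. Each class then contains at most one value of $x_1/x_2$, and $\gcd(x_1,x_2)=B^{o(1)}$ because $\delta(\Bx/B)=2$.

For the second claim, let $\alpha'$ be a copy of $\alpha$ over $C$. Then $\alpha_i\alpha_j'/(\alpha_j\alpha_i')$ is infinitesimally close to $1$. Its $k$-th power is $1+O(B^{-1+o(1)})$, by \eqref{fac} and since $|x|=B^{1+o(1)}$. So all the algebraic integers $\alpha_i\alpha_j'-\alpha_j\alpha_i'$ are $O(B^{2\eta/d-1+o(1)})$, and they vanish by \eqref{eta}. Thus $[\alpha]$ is constant on $Z_C$, and the first claim applies.
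\end{proof}

For $\#J=r+1$, let $V_J\subset\bP^r\times\bP^r$ have bihomogeneous coordinate ring
\[\bC[x_1,x_2,\alpha_i,\beta_i:i\in J]/(\alpha_i^k\beta_i-x_1+\theta_ix_2).\]
This ring is flat over $\bC[x_1,x_2]$ with integral generic fibre, so it is a domain. The same argument over $\bC[x_2]$ shows that each $\alpha_i$ is prime. Inverting the $\alpha_i$ gives a localized polynomial ring, so the ring is factorial by Nagata's criterion.

Let $\sA,\sB$ be the two hyperplane classes. Then $V_J$ is a complete intersection of $r-1$ divisors of class $k\sA+\sB$. It has dimension $r+1$, and its degree for this class is $\binom{2r}rk^r$. The same reasoning shows that fixing $[\alpha_i^k\beta_i]_{i\in J}$, with no coordinate zero, defines an irreducible variety of dimension $r$ and the same degree.

\subsection{Cases (c) and (d)}
Let $Z$ be a locus of dimension $m$, where $3\le m\le d+1$. A component of a generic fibre of the linear map $(x_1,x_2)$ on $Z$ has dimension $r\ge m-2$ and degree at most $\deg Z$. On it, $[\alpha_J]$ dominates $\bP^r$ for some $J$ of size $r+1$. Its image under $g_J$ is then the variety just described. Hence
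\[\vol(Z)\ge\binom{2r}rk^r\ge\frac{(4k)^{m-2}}{2m}\ge\frac{(4k)^m}{64d^3}.\]

Apply Theorem \ref{flag} with $C_1=(B)$, and put $m_*=\lceil\log d\rceil+2$. Let $i$ be the first index with $m_i\le m_*$, or $i=l+1$ if there is none. In the former case $\alpha$ lies on a cone of dimension at most $m_*+1$ over $K_{C_i}$, and has size $O(B^{1/k})$. So in both cases $\delta(P/C_i)\le(m_*+1)/k$, by \eqref{triv} and Lemma \ref{zero}. Corollary \ref{LP}, applied to the indices $j<i$, yields
\[n\le\frac{m_*+1}k+\frac1{4k}\sum_{m=1}^{d+1}(64d^3)^{1/\max(m,m_*)}+\ep=\frac{d+O((\log d)^2)}{4k}+\ep.\]
The implied constant is absolute. For large $c$ this contradicts (c) when $n=1$, and (d) when $n=2$.

\subsection{Volumes in one variable}
From now on $n=1$. We identify each locus $Z$ with its closure in $\bP^{d-1}\times\bP^{d-1}$, and write $Z_J$ for its image in $V_J$. Since $Z$ is defined over ${}^*\bQ$, its geometric properties are invariant under the action of the Galois group of $F$ on the indices. If $\dim Z=\dim Z_J=m$ and $\#J=m+1$, then $Z_J$ is cut out in $V_J$ by one equation, of bidegree $(a,b)$ say. Therefore
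\begin{equation}\label{hyp}\vol_J(Z)=(a\sA+b\sB)(k\sA+\sB)^{2m-1}=\binom{2m-1}mk^{m-1}(a+kb).\end{equation}
If $[\alpha_J]$ dominates $\bP^m$, then $b\ge1$. Otherwise $b=0$, and $a$ is the degree of the image of $[\alpha_J]$. The symmetric statements hold for $\beta$.

Call $Z$ \emph{horizontal} if both $[\alpha]$ and $[\beta]$ are generically finite on it, and \emph{vertical} otherwise. By \eqref{fac}, either map lowers the dimension by at most one. If $Z_C$ is horizontal, so is $Z_{C'}$ for all $C'\supset C$. By Lemma \ref{zero}, a curve $Z_C$ with $\delta(P/C)>0$ is horizontal.

\begin{lemma}\label{hor}
Let $Z=Z_C$ be horizontal of dimension $m$, with $\delta(P/C)>0$.
\begin{itemize}
\item[(i)] There is a $J$ of size $m+1$ such that $[\alpha_J]$ and $[\beta_J]$ both dominate $\bP^m$. Hence $\vol(Z)\ge\binom{2m-1}mk^{m-1}(k+1)$.
\item[(ii)] For this $J$, if $C'\supset C$ and $\dim Z_{C'}=t\ge1$, then $\vol_J(Z_{C'})\ge\binom{2t-1}tk^t$. If $t=1$, then $\vol_J(Z_{C'})\ge k+1$.
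\item[(iii)] If $m=1$ and $d\ge6$, then $\vol(Z)\ge2k$.
\item[(iv)] If $(d,k)=(5,2)$, then $\vol(Z)\ge5$ for $m=1$, and $\vol(Z)\ge22$ for $m=2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Algebraic independence on the cones over the two images of $Z$ defines two matroids of rank $m+1$ on $\{1,\dots,d\}$. Both are invariant under a transitive group. Averaging over the translates of a basis shows that, in each of them, a set $S$ has rank at least $(m+1)\#S/d$. By Edmonds' theorem \cite{Edm}, the largest common independent set has size $\min_S(\operatorname{rk}_1S+\operatorname{rk}_2S^c)=m+1$. Now use \eqref{hyp}.

(ii) The maps $[\alpha_J]$ and $[\beta_J]$ remain generically finite on $Z_{C'}$. Apply \eqref{hyp} to a subset $J'\subset J$ of size $t+1$ with $[\alpha_{J'}]$ dominant. On a curve, both $\sA$ and $\sB$ have positive degree.

(iii) If $\sA\cdot Z\ge2$, then $\vol(Z)\ge2k+1$. Otherwise $Z$ maps birationally to a line, on which the $\alpha_i$ are conjugate binary linear forms. They are pairwise non-proportional by Lemma \ref{zero}. Take the $\beta_i$ to be forms with no common zero. Then
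\begin{equation}\label{UW}\alpha_i^k\beta_i=U-\theta_iW,\end{equation}
where $U,W$ are forms of degree $\vol(Z)$, and $x=U/W$ is non-constant. The Jacobian of $U,W$ is non-zero and divisible by $\prod\alpha_i^{k-1}$. So $2\vol(Z)-2\ge d(k-1)$, which proves (iii).

(iv) For $m=1$ it remains to exclude $\vol(Z)=4$ in \eqref{UW}. A common zero of $U$ and $W$ would be the zero of some $\alpha_i$. By symmetry the quartics $U,W$ would then vanish at five points, so they are coprime. The Jacobian has degree $6$ and five of its zeros are not zeros of $W$. Hence $W$ has at least three distinct zeros.

We may take $U,W$ to have integer coefficients of size $B^{O(1)}$. At a primitive integer point where $U/W$ is an integer, $W$ divides the resultant, so it takes one of $B^{o(1)}$ values $h$. If $W$ is irreducible, then $W=h$ has $O(4^{\omega(h)})$ primitive solutions, by Bombieri and Schmidt \cite{BS}. Otherwise $W$ is a product of two coprime non-constant integer forms, and each factorization of $h$ gives $O(1)$ solutions. Thus $\delta(P/C)=0$, a contradiction.

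Now let $m=2$, and take $J$ from (i). On $Z_J$ the numbers $\sA^2,\sA\sB,\sB^2$ equal $b,a+2b,2a$. On $Z$ they are at least as large, so at least $1,3,2$. Hence $\vol(Z)=4\sA^2+4\sA\sB+\sB^2\ge22$ unless $\sA^2=1$ and $\sA\sB=3$. In that case $Z$ maps birationally to a plane, and \eqref{UW} holds with ternary linear forms $\alpha_i$ and quintics $U,W$.

The five lines $\alpha_i=0$ are distinct, by Lemma \ref{zero}, and have no common point. Label them by $\bZ/5\bZ$ using a $5$-cycle in the Galois group. Every triple is then an arithmetic progression. If three lines were concurrent, translating by the common difference would make all five concurrent. So each line meets the others in four distinct points. By \eqref{UW}, both $U$ and $W$ are singular at these points, and so vanish on the whole line. Thus $U$ and $W$ are both multiples of $\prod\alpha_i$, and $x$ is constant, a contradiction.
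\end{proof}

\begin{lemma}\label{ruled}
Let $(d,k)=(5,2)$. Let $Z=Z_C$ be a surface with $\delta(P/C)>0$ whose image $Y$ under $[\alpha]$ is a curve. Then $\vol(Z)=10$ if $Y$ is a line, and $\vol(Z)\ge20$ otherwise.
\end{lemma}

\begin{proof}
At a point $y$ of the normalization of $Y$, let $n_i(y)$ be the order of $\alpha_i$, normalized so that $\min_in_i(y)=0$. The general fibres of $Z\to Y$ are lines with Pl\"ucker coordinates $(\theta_i-\theta_j)(\alpha_i\alpha_j)^{-2}$. Put $S=\sum_y\max_{i\ne j}(n_i(y)+n_j(y))$. On $Z$ we then have $\sA^2=0$, $\sA\sB=\deg Y$ and $\sB^2=2(S-2\deg Y)$. So $\vol(Z)=2S$.

A $5$-cycle permutes the non-zero vectors $(n_i(y))_i$ and fixes none of them, so $5\mid S$. If $S=5$, these are the five unit vectors and $\deg Y=1$. Conversely, a line has $S=5$ by Lemma \ref{zero}.
\end{proof}

We call the surfaces of Lemma \ref{ruled} for which $Y$ is not a line \emph{exceptional}.

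\subsection{The real determinant}
Write $\alpha$ and $\beta$ in a rational basis, and divide each by its largest coordinate. This gives two points of $[-1,1]^{d-1}$. Fix a small rational $\ep>0$. For $s\in\ep\bN\cap[0,1]$, let $C(s)$ consist of $B$ and the dyadic cubes of side $\asymp B^{-s'/k}$ containing these two points, for all $s'\in\ep\bN\cap[0,s]$. By \eqref{fac}, at each scale either cube determines the other up to $O(1)$ choices. Define the convex decreasing function
\[M_r(t)=\begin{cases}r+1-rt&(0\le t\le1),\\ r+2-(r+1)t^{r/(r+1)}&(t\ge1).\end{cases}\]

\begin{lemma}\label{real}
Let $Z=Z_{C(s)}$ have dimension $r+1\ge2$, with $g_I$ generically finite on $Z$. Suppose that the image $Y$ of $Z$ under $[\alpha_I]$, or under $[\beta_I]$, has dimension $r$. If $\vol_I(Z)\ge(kb)^r\deg Y$, where $b>0$, then $M_r(bs)$ is admissible for $C(s)$ and the system $g_I$.
\end{lemma}

\begin{proof}
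We may assume that $s>0$. Let $u$ be the affine coordinates $\alpha_i/\alpha_{i_0}$, or $\beta_i/\beta_{i_0}$, on $Y$, and let $u_0$ be their value at $P$. Choose the basis $G_a$ greedily, with degrees $D_a\le D$. By \eqref{fac}, $G_a/x^{D_a}$ is a standard holomorphic function of $(1/x,u)$ near $(0,\operatorname{st}u_0)$. At every copy of $P$ over $C(s)$ we have $|x|=B^{1+o(1)}$ and $u-u_0\ll B^{-s/k}$.

Take Taylor expansions to a large standard order. Up to a negligible error, the determinant becomes a sum of $O(1)$ bounded multiples of determinants of monomials $x^{e_a}(u-u_0)^{\mathbf i_a}$, with integers $e_a\le D_a$. Such a determinant is at most $B^{\Sigma+o(1)}$, where $\Sigma=\sum_a(e_a-s|\mathbf i_a|/k)$. It vanishes unless the monomials $(u-u_0)^{\mathbf i_a}$ with a given $e_a$ are linearly independent on $Y$.

Let $0<\lambda\le1$, and put $\omega_a=\lambda(D-e_a)+s|\mathbf i_a|/k$. In a non-zero term, the number of $a$ with $\omega_a\le T$ is at most
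\[\frac{k^r\deg Y}{(r+1)!\,\lambda s^r}T^{r+1}+O(T^r+1).\]
Since $H\sim\vol_I(Z)D^{r+1}/(r+1)!$, it follows that
\[\sum_a\omega_a\ge\Big(\frac{r+1}{r+2}\big(\lambda(bs)^r\big)^{1/(r+1)}+o_D(1)\Big)DH.\]
Moreover $\Sigma\le(1-\lambda)\sum D_a+\lambda DH-\sum\omega_a$, and $\sum D_a\sim\frac{r+1}{r+2}DH$. Thus
\[\Sigma\le\Big(r+1+\lambda-(r+1)\big(\lambda(bs)^r\big)^{1/(r+1)}+o_D(1)\Big)\frac{DH}{r+2}.\]
Take $\lambda=\min(1,bs)$. The Galois conjugates of the determinant are treated in the same way, with $I$ replaced by its translates.
\end{proof}

\subsection{Case (b)}
Decreasing $k$ can only increase $N_3(B)$. In view of \eqref{eta}, we may therefore assume that
\[k=2,\ \ 3\le d\le5,\qquad\text{or}\qquad k\ge3,\ \ \max(6,3k-4)\le d\le3k-2.\]

Call $s$ \emph{active} if $\delta(P/C(s))>0$ and $Z_{C(s)}$ is vertical but not exceptional. Write its dimension as $r+1$, where $r=r(s)\ge1$. Lemma \ref{real} then applies with $b=b_r$, where
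\[b_r=\binom{2r+1}r^{1/r}\quad(r\le d-2),\qquad b_{d-1}=\binom{2d-2}{d-1}^{1/(d-1)}.\]
Indeed, if $r=d-1$ then the locus is all of $V_{\{1,\dots,d\}}$. If $r\le d-2$, we use \eqref{hyp} with any $I$ of size $r+2$ for which $g_I$ is generically finite. When $(d,k)=(5,2)$ we take $b_1=5$ instead. This is justified by Lemma \ref{ruled}, with the full system, if the image of $[\alpha]$ is a line, and by \eqref{hyp} if the image of $[\beta]$ is a curve.

Admissible numbers are non-negative, so an active $s$ satisfies
\[s\le\sigma_r:=b_r^{-1}\Big(\frac{r+2}{r+1}\Big)^{(r+1)/r}\le\frac34.\]
Put
\[\hat\sigma_j=\max_{j\le r\le d-1}\sigma_r,\qquad\psi(s)=\sum_{j=1}^{d-1}\min(s,\hat\sigma_j).\]

A real algebraic set of dimension at most $r$ and bounded degree meets $O(T^r)$ of the $T^{d-1}$ equal subcubes of a cube \cite{Won}. So $\delta(C(s+\ep)/C(s))\le r(s)\ep/k$ for active $s$. From now on let $s+\ep$ be the first inactive value, and put $r=r(s)$ and $C_1=C(s+\ep)$. If $0$ is inactive, put $s=0$, $r=d-1$ and $C_1=C(0)$. Since $r(s')\ge j$ forces $s'\le\hat\sigma_j$, we obtain
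\begin{equation}\label{cost}k\,\delta(C_1/B)\le\psi(s)+d\ep.\end{equation}

Apply Theorem \ref{flag} to $C_1$. If $l\ge1$, then $m_1\le r$, and $Z_1,\dots,Z_l$ are horizontal, except that $Z_1$ may be exceptional. We need non-increasing numbers $\phi_m$ with $k/v(Z_j)\le\phi_{m_j}$. Put $\gamma_m=\binom{2m-1}m^{-1/m}$, a decreasing sequence. When $r\ge d-2$ we use the full system, and Lemma \ref{hor}(i), (iii) and (iv) will supply the $\phi_m$.

When $r\le d-3$ we may take
\begin{equation}\label{weak}\phi_1=\frac k{k+1},\qquad\phi_m=\gamma_m\quad(m\ge2).\end{equation}
To see this, take $J$ from Lemma \ref{hor}(i) for $Z_1$, and use Lemma \ref{hor}(ii). If $Z_1$ is exceptional, take instead three indices with $\alpha_J$ linearly independent on $Z_1$. The image of $[\alpha_J]$ is then a curve of degree at least $2$, so $\vol_J(Z_1)\ge12$, and $\vol_J(Z_2)\ge4$ if $l=2$. In either case $(x,[\alpha_J])$ has transcendence degree at least $\#J-1$ over $K_{C(s)}$. So $J$ extends to a set $I$ of the kind used above for $Z_{C(s)}$.

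By \eqref{cost}, Lemma \ref{real} and Corollary \ref{LP},
\[k=k\,\delta(P/B)\le\Theta+O(\ep),\qquad\Theta:=\psi(s)+\Phi\big(\min\{r,M_r(b_rs)\}\big).\]
It remains to bound $\Theta$ by a number less than $k$ that does not depend on $\ep$.

Suppose first that $b_rs\le1$. Choose an integer $R\ge r$ and a number $\lambda$ with $R\lambda\ge(d-1)/b_r$. With $M=M_r(b_rs)\ge1$ we have $\psi(s)\le(d-1)s\le(R+1-M)\lambda$. Hence
\begin{equation}\label{A}\Theta\le\phi_1+R\lambda+\sum_{m=2}^R\max(\phi_m-\lambda,0).\end{equation}
Suppose next that $b_rs\ge1$. Then
\begin{equation}\label{B0}\Theta=\psi(s)+\phi_1M_r(b_rs).\end{equation}
As $M_r(t)\le3-2\sqrt t$ for $t\ge1$, this gives, for $2\le b\le b_r$,
\begin{equation}\label{B}\Theta\le\max_{1/b\le t\le3/4}\big\{\psi(t)+\phi_1(3-2\sqrt{bt})\big\}.\end{equation}
The functions in \eqref{B0} and \eqref{B} are convex between consecutive $\hat\sigma_j$. So only these points and the endpoints need to be checked.

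All entries in the next three tables are rounded up, and each sequence is decreasing.
\[\begin{array}{c|ccccccc}r\le d-2&1&2&3&4&5&6&7\\\hline\sigma_r&.75&.487&.412&.375&.353&.338&.327\end{array}\]
\[\begin{array}{c|ccccccc}d&3&4&5&6&7&10&11\\\hline\sigma_{d-1}&.629&.497&.435&.399&.375&.336&.328\end{array}\]
\[\begin{array}{c|ccccccccc}m&2&3&4&5&6&7&8&9&10\\\hline\gamma_m&.578&.465&.412&.381&.360&.346&.335&.326&.319\\(6/7)^{1/m}\gamma_m&.535&.441&.396&.369&.351&.338&.328&&\end{array}\]

\subsubsection*{The case $k\ge3$}
Here $b_r\ge3$ for all $r$. Moreover $b_r\ge10/3$ if $4\le r\le d-2$, or if $r=d-1\ge10$. For $r\ge d-2$, Lemma \ref{hor}(i) and (iii) allow $\phi_m=(k/(k+1))^{1/m}\gamma_m$ for $m\ge2$, and $\phi_1=\phi_2$. For $r\le d-3$ we use \eqref{weak}. Since $d-1\le3(k-1)$, the bound \eqref{A} gives the following.
\[\begin{array}{l|c|c|c}&R&R\lambda&\Theta-R\lambda\le\\\hline
r\ge d-2,\ k\le6&3k-3&k-1&.97\\
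r\ge d-2,\ k\ge7&3k-3&.96(k-1)&1.23\\
r\le\min(3,d-3)&3&k-1&k/(k+1)\\
4\le r\le d-3,\ k\le4&3k-5&.9(k-1)&1.1\\
4\le r\le d-3,\ k\ge5&3k-5&\max\{.9(k-1),R/3\}&k/(k+1)+.55
\end{array}\]
In every row the resulting bound for $\Theta$ is less than $k$.

In \eqref{B} take $b=3$ and enlarge $\phi_1$ to $k/(k+1)$. Bound the terms of $\psi$ with $j\ge4$ by $\hat\sigma_j$, and check $t=1/3$, $.412$, $.487$, $.75$. This gives
\[\Theta\le1.25+.777\frac k{k+1}+\sum_{j=4}^{d-1}\hat\sigma_j.\]
The sum is at most $1.125$ for $k=3$ and at most $2.074$ for $k=4$, giving $\Theta<2.96$ and $\Theta<3.95$. For $k\ge5$ it is at most $1.066+.328(3k-9)$, giving
\[\Theta\le k+.157-.016(k+1)-\frac{.777}{k+1}<k-.06.\]

\subsubsection*{The case $k=2$, $d\le4$}
By Lemma \ref{hor}(i) and \eqref{weak} we may take $(\phi_1,\phi_2,\phi_3)=(2/3,.472,.406)$. With $R=3$ and $\lambda=.369$, the bound \eqref{A} is less than $1.92$. With $b=2.44$ for $d=3$ and $b=2.71$ for $d=4$, the bound \eqref{B} is less than $1.95$.

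\subsubsection*{The case $k=2$, $d=5$}
Now $\sigma_1=.45$, so $\psi(s)\le2\min(s,.487)+2\min(s,.435)$. For $r\le2$ we use \eqref{weak}. For $r\ge3$, Lemma \ref{hor} shows that horizontal loci of dimensions $1,2,3,4$ have volumes at least $5,22,120,840$. An exceptional $Z_1$ has volume at least $20$, by Lemma \ref{ruled}. We obtain the following upper bounds for $\Theta$.
\[\begin{array}{l|l|c|c|c|c}&\phi_1,\phi_2,\dots&R&\lambda&\text{\eqref{A}}&\text{\eqref{B0}}\\\hline
r=1&2/3&1&.8&1.47&1.80\\
r=2&2/3,\ .578&2&.633&1.94&1.94\\
r\ge3,\ Z_1\text{ exceptional}&.448,\ .448,\ 0,\ 0&4&.346&1.94&1.84\\
r\ge3,\text{ otherwise}&.427,\ .427,\ .406,\ .372&4&.346&1.98&1.84
\end{array}\]

In all cases a sufficiently small $\ep$ gives a contradiction. This completes the proof of Proposition \ref{tail}, and hence of Theorems \ref{MT1} and \ref{MT2}.

\end{document}
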